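\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\dz}[1]{\|#1\|_{\mathbb T}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\vol}{vol}

\title{Real one-frequency cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the finest dominated splitting of a generic analytic
$\GL(d,\R)$ cocycle over an arbitrary irrational rotation of the circle.
On a dense open set the Lyapunov spectrum is simple, and the splitting
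consists of lines and of oriented planes on which the cocycle has nonzero
degree. Thus Herman's two-dimensional obstruction is the only way in which
the theorem of Avila, Jitomirskaya and Sadel fails over the reals. In
particular, for $d\ge3$ domination is open and dense in every homotopy
class, in the analytic topology and in every $C^r$ topology. The main point
is that two consecutive gaps of the Lyapunov spectrum cannot both be
robustly non-dominated: a critical point of one gap can be used to reverse
the sign of a resonance in the other.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A linear cocycle comes with two natural decompositions. The Oseledets
splitting separates all the Lyapunov exponents, but it is only measurable.
The finest dominated splitting is continuous and survives perturbation, but
it may be trivial. How far apart are they for a typical system? Ma\~n\'e
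\cite{M} proposed, and Bochi and Viana \cite{BV} proved, that in the lowest
regularity they generically coincide. Their perturbations destroy any gap
that is not protected by domination, and are not available in smoother
classes.

Avila, Jitomirskaya and Sadel \cite{AJS} found that Ma\~n\'e's picture
nevertheless holds for analytic cocycles over an irrational rotation,
provided the matrices are \emph{complex}. Their perturbation is an
imaginary shift of the phase, which leaves the class of real cocycles, and
the real statement is in fact false. Herman's cocycle
$\mathrm{diag}(2,1/2)R_{2\pi x}$ has distinct exponents \cite{He}, and so
do its analytic neighbors, but no cocycle homotopic to it preserves a
continuous field of real lines.

For real cocycles the problem is therefore to decide which gaps of the
Lyapunov spectrum can robustly fail to be dominated. We solve it here, in
all dimensions and for all irrational frequencies.

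\subsection{A Bochi-Viana theorem for real analytic cocycles}

Fix $\alpha\in\R\setminus\Q$ and $d\ge2$. A map $A:\R/\Z\to\GL(d,\R)$
defines the cocycle $(x,v)\mapsto(x+\alpha,A(x)v)$, with iterates
$A_n(x)=A(x+(n-1)\alpha)\cdots A(x)$. Its Lyapunov exponents
$L_1\ge\dots\ge L_d$ are given by
\[
L^k=L_1+\dots+L_k=\lim_{n\to\infty}\frac1n\int_{\R/\Z}\ln\|\Lambda^kA_n(x)\|\,dx,
\]
and the spectrum is \emph{simple} if they are distinct. A continuous
invariant splitting $\R^d=E^1_x\oplus\dots\oplus E^r_x$ is \emph{dominated}
if for some $n$ we have $\|A_n(x)v_i\|>\|A_n(x)v_{i+1}\|$ for all $x$ and
all vectors $v_i\in E^i_x$ of length one. We allow $r=1$. The cocycle is
\emph{$k$-dominated} if there is such a splitting with $r=2$ and
$\dim E^1=k$.

We call a bundle $E$ of a dominated splitting a \emph{Herman plane} if it
is two-dimensional and orientable, $A$ preserves its orientation, and the
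loop $\R/\Z\to\GL^+(2,\R)$ which represents $A|E$ in a continuous frame has
nonzero degree. This does not depend on the frame. A Herman plane persists
under $C^0$ perturbations and contains no continuous invariant line field.

As in \cite{AJS}, $C^\omega$ carries the inductive limit topology of the
Banach spaces $C^\omega_\delta$ of maps holomorphic in $|\im z|<\delta$ and
continuous up to the boundary.

\begin{thm}\label{main}
For every $\alpha\in\R\setminus\Q$ there is a dense open subset of
$C^\omega(\R/\Z,\GL(d,\R))$ on which the Lyapunov spectrum is simple and
there is a dominated splitting whose bundles are lines and Herman
planes.\footnote{Our perturbations may decrease the width of the strip of
analyticity. We do not prove density in a fixed space $C^\omega_\delta$.}
\end{thm}

This splitting is the finest one, and direct sums show that every sequence
of lines and planes occurs on an open set. Having such a splitting is a
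$C^0$ open condition, and analytic maps are dense in $C^r$. Hence:

\begin{cor}\label{cor}
Let $\alpha\in\R\setminus\Q$ and $r\in\{0,1,\dots,\infty,\omega\}$. The
cocycles with a dominated splitting into lines and Herman planes are open
and dense in $C^r(\R/\Z,\GL(d,\R))$. In particular, for $d\ge3$ every
cocycle is a $C^r$ limit of cocycles with a nontrivial dominated
splitting.
\end{cor}

\subsection{Acceleration and domination}

For analytic $A$, real or complex, the function
$y\mapsto L^k(A(\cdot+iy))$ is convex. Its right derivative at $0$, divided
by $2\pi$, is the \emph{acceleration} $\omega^k$ \cite{Av1,AJS}. We use the
following results of \cite{AJS}.
\begin{itemize}
\item[(F1)] $L^k$ is jointly continuous in the frequency and the analytic
cocycle at every point with irrational frequency.
\item[(F2)] If $L_k>L_{k+1}$, then $A$ is $k$-dominated if and only if
$L^k(A(\cdot+iy))$ is affine near $y=0$. Moreover $A(\cdot+iy)$ is
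$k$-dominated for all small $y\ne0$.
\item[(F3)] Dominated splittings depend holomorphically on the phase and on
the cocycle. If $A$ is $k$-dominated, $-\omega^k$ is the winding number of
the multiplier of $\Lambda^kA$ on its dominating line.
\end{itemize}
For real $A$ the function $L^k(A(\cdot+iy))$ is even. So if the spectrum is
simple, $\omega^k$ is a nonnegative integer, which vanishes exactly when
$A$ is $k$-dominated. Also $\omega^0=\omega^d=0$.

Let us call a real analytic cocycle \emph{stable} if it has a neighborhood
in $C^\omega(\R/\Z,\GL(d,\R))$ where the spectrum is simple and all the
$\omega^k$ are constant. Theorem \ref{main} follows from the next three
results.

\begin{thm}\label{adjacent}
If $A$ is stable and $\omega^k>0$, then $\omega^{k-1}=\omega^{k+1}=0$.
\end{thm}

In this situation $L_k$ and $L_{k+1}$ are the exponents of a
two-dimensional bundle $E$ of a dominated splitting.

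\begin{thm}\label{plane}
If $A$ is stable and $\omega^k>0$, then $E$ is a Herman plane, of degree
$\pm\omega^k$.
\end{thm}

\begin{thm}\label{simple}
Cocycles with simple spectrum are dense in $C^\omega(\R/\Z,\GL(d,\R))$.
\end{thm}

The mechanism is as follows. At a given time scale, the failure of
$k$-domination is carried by exactly $2\omega^k$ critical points, and
stability forces them to be real. They can be moved independently, and far
enough to put two of them on the same orbit, $n$ iterates apart. They then
interact through an equation
\[
(z-a)(z-a')+c=0,\qquad |c|\approx e^{-n(L_k-L_{k+1})},
\]
so stability requires $c<0$. In dimension two the sign of $c$ is
topological. In higher dimension $c$ has two further factors, which are
minors of orders $k-1$ and $k+1$. Hence $c$ changes sign when a critical
point of a neighboring gap is pushed across the orbit.

The closest earlier result concerns $d=2$. Wang and Xu \cite{WX} recently
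proved that for every irrational frequency uniform hyperbolicity is dense
among $\SL(2,\R)$ cocycles homotopic to the identity, in $C^r$ and on each
fixed strip, answering a question of Avila. The $C^0$ case is in
\cite{ABD}. For Schr\"odinger cocycles this is closely tied to Cantor
spectrum at positive exponent \cite{GS2,HSY,GJY}. The idea that a resonance
between critical points of opposite signs opens a gap goes back to Sinai
\cite{Si}; see \cite{Y,GS2,WZ,WX} for its development. For $d\ge3$ we know
of no earlier density theorem for domination among real smooth or analytic
cocycles. On tori of higher dimension there are further topological
obstructions, even for complex cocycles \cite{DK2}.\footnote{Over the
circle and for $d\ge3$, every homotopy class of real cocycles contains
$k$-dominated ones: add a rotation block to a constant diagonal matrix. The
remark on real one-frequency cocycles in \cite{DK2} should be read for
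$2\times2$ matrices.}

Theorem \ref{simple} for $\SL(2,\R)$ is due to Avila \cite{Av2}, and we use
that case. His method extends to the top exponent of symplectic cocycles
\cite{X}, but it rests on a monotonicity which $\GL(d,\R)$ lacks. We use
instead a volume computation at rational frequencies, built from classical
tools for integrable systems \cite{Be,Gr,Sk} and the tropical Cramer rule
\cite{RST}.

For Schr\"odinger cocycles the acceleration is known to count zeros of
determinants \cite{HS} and neutral directions of the dual cocycle
\cite{GJYZ}. Our count of critical points is a relative of these results,
and its proof uses Lagrange interpolation in the spirit of \cite{J}.

\section{Critical points}\label{crit}

Domination fails when a direction expanded in the past falls into the
hyperplane contracted in the future. For Liouville frequencies such an
event can be located only at a given time scale $N$, up to errors that are
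exponentially small in $N$. We first set up a language which discards these
errors.

\subsection{Conventions}

Most objects below are sequences, indexed by an integer that is never
written. We fix a nonprincipal ultrafilter on the indices and take all
limits along it, including those in $o(\cdot)$, $O(\cdot)$ and $\asymp$.
This replaces repeated passage to subsequences. The constants
$c,C,K,\epsilon$ do not depend on the index.

Given integers $N\to\infty$, we call a number or matrix $a$
\[
\text{\emph{moderate} if }\|a\|\le e^{o(N)},\quad
\text{\emph{negligible} if }\|a\|\le e^{-cN}\text{ for some }c>0,
\]
and a \emph{unit} if $\|a\|=e^{o(N)}$. For matrices this refers only to the
Hilbert--Schmidt norm. We write $N$-unit, etc., when needed. A moderate
quantity is either negligible or a unit, and moderate complex numbers
modulo negligible ones form a field $\K$.

Two remarks are used constantly. If a function is moderate, negligible or a
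unit at every point of a set (that is, along every sequence of points),
then it is so uniformly, as one sees by taking nearly extremal points. And
countably many positive units are bounded below by a single positive unit,
by a diagonal argument.

The words \emph{near a point} mean: on a polydisc around it whose radius is
a sufficiently small unit. If $f$ is holomorphic and moderate near a point,
Cauchy's estimates show that its Taylor coefficients are moderate. They
define a power series $[f]$ over $\K$. If $f$ is a unit at the point, it is
constant up to relative error $o(1)$ near the point.

Write $\dz z=\operatorname{dist}(z,\Z)$. A \emph{denominator} is the
denominator of a continued fraction approximant of $\alpha$. We call $N$ a
\emph{scale} if there are denominators $q,Q$ with
\begin{equation}\label{scale}
q\to\infty,\qquad q=o(N),\qquad N=o(Q),\qquad \ln(Q/N)=o(q).
\end{equation}
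Arbitrarily large scales exist: take $Q$ much larger than $q$ and
$N=\lfloor Q/q\rfloor$. At a scale, $\dz{l\alpha}\ge1/(2Q)$ is a unit for
$0\ne l=O(N)$. A \emph{window} is an interval of integers $W=[a,b)$ with
$a,b=O(N)$ and $|W|\asymp N$. A time $l\in W$ is \emph{inside} $W$ if its
distances to both ends are $\asymp N$.

Fix positive numbers $t\to0$ and let $S=\{|\im z|\le t\}\subset\C/\Z$. The
following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{interp}
Let $N$ be a scale. Consider a bounded number of orbit segments
$\{z_i+l\alpha:l\in W_i\}\subset S$ over windows $W_i$, such that the
distance between any two of their points is a unit. Then any jets of
bounded order and size at most $1$ at these points are realized by a
trigonometric polynomial which is moderate on $|\im z|\le3t$. It can be
taken real if the points and jets are real.
\end{lemma}

\subsection{Admissible cocycles}

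Until the end of Section \ref{res} we fix a stable cocycle $A^\circ$. The
numbers $L_k,L^k,\omega^k$ refer to $A^\circ$, and
\[
\gamma_k=L_k-L_{k+1}>0,\qquad m_k=2\omega^k.
\]
A cocycle $A$, possibly complex, is \emph{admissible} if it is holomorphic
in $|\im z|<3t$ and $\lim\eta^{-1}\sup\|A-A^\circ\|<1$. Here $\eta>0$ is
chosen small enough in terms of $t$, and we use only scales which are large
enough in terms of $t$ and $\eta$. In particular $t$ and $\eta$ are units
and $A^{\pm1}$ is bounded. Put
\[
F^k_n=e^{-nL^k}\Lambda^kA_n,\qquad
A_W(z)=A_{b-a}(z+a\alpha),\qquad F^k_W(z)=F^k_{b-a}(z+a\alpha).
\]
We drop $k$ from $F^k,\gamma_k,m_k$ when it is fixed. For admissible $A$,
$1\le k<d$ and $n\asymp N$ we have:
\begin{itemize}
\item[(E1)] On $|\im z|\le2t$, $F_n$ is moderate and
$\|\Lambda^2F_n\|\le e^{-\gamma n+o(N)}$.
\item[(E2)] On $t/2\le|\im z|\le2t$, $A$ is $k$-dominated and
$F_n(z)^{-1}\Pi(z+n\alpha)$ is moderate, where $\Pi$ is the invariant
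projection to the dominating line of $\Lambda^kA$. So $F_n$ is a unit
there.
\item[(E3)] Some matrix coefficient $f_n=\langle\phi,F_n\psi\rangle$ is a
unit on $\partial S$ and has $mn+o(N)$ zeros in $S$. The measure
$\frac1{2\pi}\Delta\ln\|F_n\|$ gives $S$ mass $mn+o(N)$.
\item[(E4)] If $A$ is real, it is $k$-dominated on every circle $\im z=y$
with $0<|y|\le t$.
\end{itemize}
Indeed, on $t/2\le|\im z|\le2t$ the cocycle $A^\circ$ is $k$-dominated with
exponent $L^k+O(t)$, and domination is robust. Unique ergodicity gives (E2)
and the upper bound for $F_n$ there. The maximum principle extends the
bound inside. In operator norms
$\|\Lambda^2\Lambda^kB\|=\|\Lambda^{k-1}B\|\|\Lambda^{k+1}B\|$, and $F_n^d$
is a unit, which gives (E1). For (E3) choose a covector $\phi$ and a vector
$\psi$ of length one with $\langle\phi,\Pi(z)\psi\rangle\ne0$ on
$\partial S$. Around $\partial S$, both $f_n$ and $F_n$ are then the
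product of $n$ multipliers times a factor bounded above and below
independently of $n$. By (F3) the multiplier has winding numbers
$\mp\omega^k$ on $\im z=\pm t$. The argument principle and Green's formula
give (E3). Finally, a real admissible $A$ has simple spectrum, and
acceleration $\omega^k$ both at height $0$ (by stability) and at height
$t$. So all its exponents are affine on $[0,t]$ and distinct, and (F2)
gives (E4).

We also recall two standard facts on products of matrices of nearly rank
one. The first is the avalanche principle \cite{GS1}, in the complex form
of \cite[Proposition 4.6]{DK1}. The second is the cone criterion
\cite[Lemmas 3.1, 3.2]{AJS}, applied to the cocycle and to its adjoint.
\begin{itemize}
\item[(AP)] If $g_1,\dots,g_J$ are moderate, the $\Lambda^2g_i$ are
negligible and the $g_{i+1}g_i$ are units, then for any $J$
\[
\ln\|g_J\cdots g_1\|=\sum_{i=1}^{J-1}\ln\|g_{i+1}g_i\|
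-\sum_{i=2}^{J-1}\ln\|g_i\|+J\cdot(\text{negligible}).
\]
\item[(C)] There is a constant $C_1$ with the following property. If $\rho$
is small and $\|F_n\|\le\rho^{-1}$, $\|F_{2n}\|\ge\rho$,
$\|\Lambda^2F_n\|\le\rho^{C_1}$ on a horizontal circle, then $A$ is
$k$-dominated on it and $\|F_n(z)^{-1}\Pi(z+n\alpha)\|\le\rho^{-C_1}$.
\end{itemize}

\subsection{Counting}

Fix a scale, an admissible $A$ and an index $k$. For a window $W$ and
$z\in S$ let $\mu_W(z)$ be the order of vanishing in $\zeta$ of the series
$[F_W(z+\zeta)]$. Thus $\mu_W(z)>0$ means that $F_W(z)$ is negligible.

\begin{lemma}\label{order}
$\mu_W(z)\le m$.
\end{lemma}

\begin{proof}
Let $\mu_W(z)\ge J\ge1$ and $n=KN$. The same inequality holds for every
window containing $W$. So the $(J-1)$-jet of $f_n$ is negligible at
$n-|W|$ consecutive points of the orbit of $z$. By Lemma \ref{interp} these
jets become zero after we subtract a negligible function. Rouch\'e's
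theorem and (E3) give $J(n-|W|)\le mn+o(N)$. Now let $K$ be large.
\end{proof}

So the $m$-jet of $F_W$ is a unit, uniformly on $S$. It follows that for
every sufficiently small unit $\delta$ and every $z\in S$,
\begin{equation}\label{rescale}
\begin{gathered}
\text{a scalar multiple of }F_W(z+\delta\zeta)
\text{ converges locally uniformly in }\zeta\in\C\\
\text{to a nonzero polynomial of degree}\le m\text{ divisible by }\zeta^{\mu_W(z)}.
\end{gathered}
\end{equation}
The scalar is a unit. The limit is $\zeta^{\mu_W(z)}$ times a constant if
$\delta$ is also small in terms of the derivative of order $\mu_W(z)$
at $z$.

By (E1), $[F_W]$ has rank one over $\K[[\zeta]]$. Hence
\[
[F_{[a,b)}(z+\zeta)]=\zeta^{\mu_{[a,b)}(z)}\,u_b\otimes s_a,
\]
where the vector $u_b$ and the covector $s_a$ do not vanish at $\zeta=0$.
By the cocycle identity, up to invertible factors $u_b$ depends only on $b$
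and $s_a$ only on $a$. Let $\mu(z)$ be the order of vanishing of
$\langle s_0,u_0\rangle$. For $l$ inside $[a,b)$ we get
\begin{equation}\label{add}
\mu_{[a,b)}(z)=\mu_{[a,l)}(z)+\mu(z+l\alpha)+\mu_{[l,b)}(z).
\end{equation}
We call $z$ \emph{$k$-critical}, of multiplicity $\mu(z)$, if $\mu(z)>0$.
Two points are \emph{equivalent} if $\dz{z-z'-l\alpha}$ is negligible for
some $l=o(N)$. Equivalent points have the same multiplicity, since
$A_l^{\pm1}$ is moderate for $l=o(N)$. If $z+l\alpha$ is critical we call
$l$ a \emph{critical time} of $z$. Critical times are counted modulo
$o(N)$.

\begin{lemma}\label{times}
$\mu_W(z)=\sum\mu(z+l\alpha)$, summed over the critical times inside $W$.
\end{lemma}

\begin{proof}
By \eqref{add} and induction it is enough to show that $\mu_W(z)=0$ if
there is no critical time inside $W$. Call $W'\subset W$ bad if
$F_{W'}(z)$ is negligible. If a bad window is cut into two windows, one of
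them is bad, by \eqref{add}. Since $A^{-1}$ is bounded, a bad window stays
bad when $\epsilon N$ is trimmed from each end, for small $\epsilon$.

If $W$ is bad we thus find bad windows $W_i$ of length at most $2^{-i}|W|$,
each inside the previous one, and a time $l$ inside all of them. Cutting
$W_i$ at $l$ and trimming gives a bad window which is disjoint from $W_j$
for large $j$. So $W$ contains $m+1$ disjoint bad windows, contrary to
Lemma \ref{order}.
\end{proof}

Let $\sigma_W=\frac1{2\pi}\Delta\ln\|F_W\|$, a positive measure on $S$.

\begin{lemma}\label{count}
There are finitely many equivalence classes of critical points. If
$x_1,\dots,x_p$ represent them, then $\sum_j\mu(x_j)=m$. For any window $W$
and any $\chi:S\to[0,1]$ with moderate Lipschitz constant,
\begin{equation}\label{riesz}
\int\chi\,d\sigma_W=\sum_j\mu(x_j)\sum_{l\in W}\chi(x_j-l\alpha)+o(N).
\end{equation}
\end{lemma}

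\begin{proof}
Take any inequivalent critical points $x_1,\dots,x_p$. After negligible
changes we may assume that $\dz{x_i-x_j-l\alpha}$ is zero or a unit for
every $l=O(N)$. Let $Z=\{x_j-l\alpha:l\in W\}$, and give each $z\in Z$ the
weight $\sum\mu(x_j)$, summed over its representations. The discs of a
small unit radius $\delta$ around the points of $Z$ are disjoint. By
\eqref{rescale} each has $\sigma_W$-mass at most $m+o(1)$.

Fix $\epsilon>0$. For all but $O(\epsilon N)$ points $z\in Z$, the times at
which $z$ visits $\{x_j\}$ stay $\epsilon N$ away from the ends of $W$. For
these $z$, Lemma \ref{times} and \eqref{rescale} show that the mass of the
disc is at least the weight of $z$, up to $o(1)$. By (E3),
$\sum\mu(x_j)\le m$.

We may therefore assume that the list is complete. For the same points $z$
the weight now equals $\mu_W(z)$. So for small $\delta$ it equals the mass
of the disc, up to $o(1)$. Outside all the discs $\mu_W=0$. The density of
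$\sigma_W$ is $\|F_W\wedge F_W'\|^2/(\pi\|F_W\|^4)$, and this expression
is additive for tensor products. Let $W',W''$ be the initial and final
pieces of $W=[a,b)$ of length $\epsilon N$. The factor $s_a$ occurs in
$[F_{W'}]$ and the factor $u_b$ in $[F_{W''}]$. Hence, outside the discs,
$\sigma_W\le\sigma_{W'}+\sigma_{W''}$ up to a negligible density. This part
has mass $O(\epsilon N)$ by (E3).

Taking $\delta$ small in terms of $\chi$ we obtain \eqref{riesz} with error
$O(\epsilon N)$ for every $\epsilon$. The case $\chi=1$ gives
$\sum\mu(x_j)=m$.
\end{proof}

\subsection{Reality}

Stability enters the argument through the next lemma. It is important that
$C_0$ does not depend on the window.

\begin{lemma}\label{real}
There is $C_0=C_0(A^\circ)$ such that for every real admissible $A$, every
window $W$ and every $z\in S$ with $|\im z|\ge e^{-|W|/C_0}$,
\[
\|F_W(z)\|\ge|\im z|^{C_0}e^{-o(N)}.
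\]
In particular, critical points of $A$ have negligible imaginary part.
\end{lemma}

\begin{proof}
We may take $W=[0,n)$ and $\im z>0$. Let $y=\min(\im z,e^{-\epsilon N})$
with $\epsilon$ small, and let $\rho=y^{2m+2}$. Cover $S$ by a moderate
number of discs of small unit radius. By \eqref{rescale} and Hurwitz's
theorem, on each of them some entry of $F_{2n}$ is a unit times a monic
polynomial of degree at most $m$. So $\{\|F_{2n}\|<\rho\}$ is covered by a
moderate number of discs of radius $y^2$. Since $y$ is negligible, some
circle $\im z=y'\in(y/2,y)$ misses them all. If $C_0$ is large, (C) applies
on this circle.

By (E4) and (F3), $F_n(z)^{-1}\Pi(z+n\alpha)$ is holomorphic on
$y'\le\im z\le t$. Its norm is at most $\rho^{-C_1}$ on both boundary
circles, and hence in between. As $\|\Pi\|\ge1$, we get
$\|F_n(z)\|\ge\rho^{C_1}$. Finally let $\epsilon\to0$.
\end{proof}

\subsection{A normal form}

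Here $A$ may depend holomorphically on parameters, and ``near'' refers to
the phase and the parameters together. If $F_W$ is a unit at a point, take
the row and the column through its largest entry. By (E1), near that point
\begin{equation}\label{rankone}
F_W=u\otimes s+O(e^{-\gamma|W|+o(N)}),\qquad u,s\text{ holomorphic units}.
\end{equation}
If $F^k_W$ is a unit for every $k$, then near that point $A_W=UDV$, where
$U^{\pm1},V^{\pm1}$ are holomorphic and moderate, and $D$ is diagonal with
entries $e^{|W|L_i}\cdot(\text{unit})$. To see this, perform Gaussian
elimination in the singular bases of $A_W$ at the point. The entries of the
triangular factors are quotients of a minor by the leading minor of the
same order. For real data all factors are real on real points.

Now let $l_1<\dots<l_r$ be the critical times of $z$ inside $W$, for all
$k$ together. Cut $W$ at these times, write the product over the $i$-th
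piece as $U_iD_iV_i$, and put $g_i=V_iU_{i-1}$. Near $z$,
\begin{equation}\label{nf}
A_W=U_r\,D_rg_rD_{r-1}\cdots g_1D_0\,V_0 .
\end{equation}
Let $\Delta_k$ denote the leading principal minor of order $k$. Each
$\Lambda^kD_i$ has one entry relative to which all others are negligible.
Therefore
\begin{equation}\label{minors}
F^k_W=\Delta_k(g_1)\cdots\Delta_k(g_r)\cdot(\text{unit})+(\text{negligible}),
\end{equation}
and the order of $[\Delta_k(g_i)]$ in the phase is the multiplicity of
$z+l_i\alpha$ as a $k$-critical point.

\section{Moving the critical points}\label{move}

Assume $M=\sum_km_k>0$. Give each index $j\in\{1,\dots,M\}$ a \emph{type}
$k(j)$, so that $m_k$ indices have type $k$. For a bounded convex set
$\Xi\subset\R^M$ let $\Xi_\rho$ be its open $\rho$-neighborhood in $\C^M$,
in the maximum norm. We say that $\Xi_\rho$ is \emph{realized at scale $N$}
if there is a holomorphic family of admissible cocycles $A^\theta$,
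$\theta\in\Xi_\rho$, real for real $\theta$, such that
\begin{itemize}
\item $\theta_j$ is a $k(j)$-critical point of $A^\theta$;
\item $\dz{\theta_i-\theta_j-l\alpha}$ is a unit if $i\ne j$ have the same
type and $|l|\le N$.
\end{itemize}
By Lemma \ref{count}, the $\theta_j$ then have multiplicity one and
represent all the critical points.

\begin{lemma}\label{first}
At every scale there is a cube $\Xi$, whose side $\rho$ is a unit, such
that $\Xi_\rho$ is realized.
\end{lemma}

\begin{proof}
A \emph{critical orbit} is a critical point, for any $k$, taken modulo
negligible errors and translations by $l\alpha$ with $l=O(N)$. There are at
most $M$ of them. Choose a real admissible $A$ with the largest possible
number $p$ of critical orbits. By Lemma \ref{real} they are represented by
real critical points $z_1,\dots,z_p$. Let $W$ have all their critical times
inside it. We claim that the total multiplicity $\mu$ on the orbit of
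$z_1$, over all times and all $k$, is one.

Write \eqref{nf} at $z_1$. Let $X=(X_1,\dots,X_r)$ be $d\times d$ matrices.
By Lemma \ref{interp} there is a moderate trigonometric polynomial $G_X$,
linear in $X$ and real for real $X$, which vanishes at all the points
$z_j+l\alpha$, $l\in W$, except that
$G_X(z_1+l_i\alpha)=V_i^{-1}X_iU_{i-1}^{-1}$. For $X$ near $0$ the cocycle
$A(I+G_X)$ is admissible. Its products over $W$ at $z_2,\dots,z_p$ are
those of $A$. At $z_1$ the only change is that $g_i$ becomes $g_i+X_i$.

Apply \eqref{nf} to this family and let
$f(\zeta,X)=\prod_{i,k}\Delta_k(g_i(z_1+\zeta,X))$. By \eqref{minors},
\begin{equation}\label{sqfree}
[f](0,X)=(\text{invertible})\cdot\prod_{i,k}\Delta_k([g_i(z_1)]+X_i)
\quad\text{in }\K[[X]].
\end{equation}
For $X$ near $0$, $f$ has exactly $\mu$ zeros near $\zeta=0$, and each lies
on a critical orbit different from those of $z_2,\dots,z_p$. By maximality,
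for real $X$ these zeros are negligibly close to their mean $a(X)$. So the
Weierstrass polynomial of $f$ differs negligibly from $(\zeta-a(X))^\mu$
for real $X$, and by the two constants theorem for complex $X$ near $0$.
Thus $[f](0,X)$ is an invertible series times $[a]^\mu$, and $[a](0)=0$.
But the product in \eqref{sqfree} consists of distinct irreducible
polynomials. It is squarefree, and it remains so in $\K[[X]]$. Hence
$\mu=1$.

The same holds for every orbit, so $p=M$. Number the $z_j$ according to
their types. Perturb as above at all of them at once, adding a parameter
$v_j$ to the entry $(k,k)$, $k=k(j)$, of the single matrix $g$ belonging to
$z_j$. The zero $x_j(v)$ of $\Delta_k(g)$ is holomorphic near $v=0$, real
for real $v$, and critical. Since
$\partial\Delta_k/\partial g_{kk}=\Delta_{k-1}(g)$ is a unit, the matrix
$\partial x_j/\partial v_i(0)$ is diagonal with unit entries, up to a
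negligible error. By the inverse function theorem we can take
$\theta=x(v)$ as coordinates near $x(0)$.
\end{proof}

The cube just obtained may be too small to contain a resonance of order
$N$. To reach one we pass to a larger scale while keeping the size of the
parameter set.

\begin{lemma}\label{jump}
Let $N=o(N')$ be scales such that
\begin{equation}\label{returns}
\dz{l\alpha}\text{ is an $N$-unit whenever }|l|\asymp N'.
\end{equation}
Let $\Xi_\rho$ be realized at scale $N$, with $\rho$ an $N$-unit. Assume
that for $\xi\in\Xi$ and $i\ne j$ of the same type,
\begin{equation}\label{sep}
\dz{\xi_i-\xi_j-l\alpha}\text{ is an $N$-unit whenever }|l|\le N'.
\end{equation}
Then $\Xi_{\rho'}$ is realized at scale $N'$ for some $N$-unit $\rho'$.
\end{lemma}

\begin{proof}
Decrease $\rho$ so that $\rho<t/10$ and the distances in \eqref{sep} exceed
$10\rho$ on $\Xi_\rho$. Fix $k$, and consider only indices of type $k$.

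\emph{Location.} Fix $\theta\in\Xi_\rho$. Let $W\subset[-N'/2,N'/2]$ be an
$N'$-window made of blocks $W_i$ of length $N$. The sets
$Z_j=\{\theta_j-l\alpha:l\in W\}$ are $10\rho$ apart. Suppose the distance
from $z$ to $\bigcup Z_j$ is an $N$-unit. Then the products over pairs of
consecutive blocks are $N$-units by Lemma \ref{times}, and (AP) gives
\begin{equation}\label{ap}
\ln\|F_W(z)\|=\sum_i\ln\|F_{W_i\cup W_{i+1}}(z)\|
-{\sum_i}'\ln\|F_{W_i}(z)\|+\frac{N'}N(\text{$N$-negligible}),
\end{equation}
where the two end blocks are omitted from the second sum. In particular
$F_W(z)$ is an $N'$-unit.

Let $x$ be critical at scale $N'$. Apply the above to
$W\approx[-\epsilon N',\epsilon N')$. We find $j$ and $|l|\le\epsilon N'$
with $\dz{x+l\alpha-\theta_j}$ $N$-negligible. By \eqref{sep} and
\eqref{returns}, neither $j$ nor $l$ modulo $o(N')$ depends on $\epsilon$.
So $l=o(N')$. Thus each $N'$-critical class has a representative
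$N$-negligibly close to exactly one $\theta_j$. Let $\mu_j$ be the total
multiplicity attached in this way to $\theta_j$.

Take a cutoff $\chi$ which is $1$ on the $\rho$-neighborhood of $Z_j$, is
supported in the $2\rho$-neighborhood, and has $N$-moderate derivatives. By
\eqref{riesz} at scale $N'$, $\int\chi\,d\sigma_W=\mu_j|W|+o(N')$. On the
other hand we can integrate \eqref{ap} against $\Delta\chi/2\pi$. By
\eqref{riesz} at scale $N$, each pair contributes $2N+o(N)$ and each block
$N+o(N)$. So the same integral is $|W|+o(N')$, and $\mu_j=1$.

\emph{Local branches.} Fix $j$, and let $n=\lfloor N'/4\rfloor$ and
$W=[-n,n)$. Choose an $N$-unit $r<\rho$ with $\dz{l\alpha}>3r$ for
$n/3\le|l|\le2n$. Suppose that $\theta\in\Xi_{\rho/2}$,
$|z-\theta_j|\le r$ and $F_W(z)$ is $N'$-negligible. By the first step, $z$
has exactly one critical time $l$ inside $W$. It has multiplicity one,
belongs to the class attached to $\theta_j$, and satisfies $|l|\le n/2$.
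Apply \eqref{rankone} on both sides of $l$. Near $(\theta,z)$, in the sense
of $N'$, we get
\[
F_W=(z-a(\theta))\cdot(\text{$N'$-unit})+O(e^{-\gamma n/2+o(N')})
\]
with $a$ holomorphic. So $\|F_W\|^2$ has a unique local minimum $z(\theta)$
there. It is smooth in $\theta$ and $N'$-negligibly $C^1$ close to
$a(\theta)$.

Let $\Gamma$ be the set of pairs $(\theta,z)$ with $|z-\theta_j|<r$ such
that $\|F_W\|$ has a local minimum at $z$, of value at most
$e^{-\gamma n/3}$. We have shown that, where $|z-\theta_j|\le r/2$, the set
$\Gamma$ is locally a graph over balls of a fixed $N'$-unit radius
$\delta$. A branch can therefore be continued along any path as long as
$|z-\theta_j|\le r/2$. Over every $\theta$ there is a point of $\Gamma$
which is $N$-negligibly close to $\theta_j$.

\emph{Continuation.} All points of $\Gamma$ over $\theta$ lie on one
critical orbit. So they have the same imaginary part $h(\theta)$, up to an
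$N'$-negligible error. Convolve $h$ with a smooth radial kernel of radius
$\delta/2$. Since $\im a$ is harmonic, the result $\tilde h$ is
$N'$-negligibly $C^2$ close to $\im a$ for every local branch. Thus
$\tilde h-\im\theta_j$ and its Laplacian are $N$-negligible. By the
interior gradient estimate on balls of radius $\rho/10$, its gradient is
$N$-negligible on $\Xi_{\rho/3}$. By the Cauchy--Riemann equations the same
holds for the derivative of $z(\theta)-\theta_j$, on every branch.

Start over a real $\theta$ with a point of $\Gamma$ that is $N$-negligibly
close to $\theta_j$. It is real, by Lemma \ref{real} and local uniqueness.
Its continuation stays $N$-negligibly close to $\theta_j$. So it defines a
function $z_j$ on the convex set $\Xi_{\rho/3}$, with
$z_j(\bar\theta)=\overline{z_j(\theta)}$. By \eqref{returns} the critical
time of $z_j(\theta)$ is $o(N')$, that is, $z_j(\theta)$ is $N'$-critical.

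Finally, $\bar\partial z_j$ is $N'$-negligible. H\"ormander's $L^2$
estimate on a bounded convex domain and interior regularity give a
holomorphic $x_j$ which is $N'$-negligibly close to $z_j$ on
$\Xi_{\rho/4}$. We symmetrize it so that it is real on real points. The map
$x=(x_1,\dots,x_M)$ is $N$-negligibly close to the identity, so it has a
holomorphic inverse on $\Xi_{\rho/5}$. The family $A^{x^{-1}(\theta)}$
realizes $\Xi_{\rho/5}$ at scale $N'$.
\end{proof}

The next lemma contains all the case analysis on the frequency. We write
$q^+$ for the denominator following $q$.

\begin{lemma}\label{choice}
There are scales $N=o(N')$ satisfying \eqref{returns}, a cube $\Xi^0$ of
$N$-unit side $\rho$ with $\Xi^0_\rho$ realized at scale $N$, and an
$N$-moderate denominator $q$ with $q\rho\to\infty$, such that one of the
following holds.
\begin{itemize}
\item[\rm(A)] $N'=q$, and each of $q^+,q^{++},\dots$ is $O(q)$.
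\item[\rm(B)] $q=o(N')$, $N'=o(q^+)$, and $N'/q^+$ is an $N$-unit.
\end{itemize}
\end{lemma}

\begin{proof}
For any denominator $q$ we have
\begin{equation}\label{arith}
\dz x\ge\dz{qx}/q,\qquad
|l|/(2q^+)\le\dz{ql\alpha}\le|l|/q^+\quad\text{for }l=o(q^+).
\end{equation}
Take a scale $N$ as in \eqref{scale}; then $Q$ is moderate. Take the cube
of Lemma \ref{first}, with $\rho\le1/Q$. Let $q_0<\rho^{-2}\le q_0^+$ be
consecutive denominators, so that $q_0\ge Q$.

Suppose $q_0^+$ is not moderate. Then $N_1=\lfloor\rho^2q_0^+\rfloor$ is a
scale, with denominators $q_0,q_0^+$, and the pair $N,N_1$ satisfies
\eqref{returns} by \eqref{arith}. Outside a set of relative measure
$O(\rho)$, the points $\xi$ of the cube satisfy
$\dz{q_0(\xi_i-\xi_j)}\ge2\rho^2$ for all $i\ne j$. For such a point
\eqref{sep} follows from \eqref{arith}. Lemma \ref{jump}, applied to
$\{\xi\}$, gives a cube at scale $N_1$ whose side $\rho_1$ is an $N$-unit.
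Then $q_0^+\rho_1\to\infty$, and $q_0^+$ is $N_1$-moderate. We rename
$N_1,\rho_1$ as $N,\rho$.

In all cases $q=q_0^+$ is now $N$-moderate, with $q\rho\to\infty$ and
$N=o(q)$. If each later denominator is $O(q)$, put $N'=q$. This is a scale,
since a diagonal argument gives a denominator whose ratio to $q$ tends to
infinity as slowly as we wish. Condition \eqref{returns} is clear.
Otherwise, after replacing $q$ by a denominator which is $O(q)$, we have
$q^+/q\to\infty$. Put $N'=\lfloor q^+/R\rfloor$ with
$R=\min(q,(q^+/q)^{1/2})$. This is a scale with denominators $q,q^+$, and
\eqref{returns} follows from \eqref{arith}.
\end{proof}

Call a pair of coordinates \emph{nonresonant} if $\dz{\xi_i-\xi_j-l\alpha}$
is an $N$-unit for all $l=O(N')$. Given some coordinates of a point of
$\Xi^0$, the remaining ones can be chosen so that every pair involving one
of them is nonresonant. In case (A) each new coordinate has to avoid only a
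moderate number of points. In case (B) it is enough to require
$\dz{q(\xi_i-\xi_j)}\ge1/(4M)$.

\section{Resonances and their signs}\label{res}

We keep the data of Lemma \ref{choice}. Unless marked otherwise, the words
unit, negligible and near now refer to $N'$.

\begin{proof}[Proof of Theorem \ref{adjacent}]
Suppose that $m_k>0$ and $m_{k'}>0$, where $k'=k\pm1$. Since $m_k$ is even,
we may assume that the indices $1,3$ have type $k$ and that $2$ has type
$k'$. Any $q$ consecutive multiples of $\alpha$ are $2/q$-dense modulo one,
and $q\le N'$, $q\rho\to\infty$. So there is $\xi\in\Xi^0$ with
\[
\xi_2\equiv\xi_1+l\alpha,\quad\xi_3\equiv\xi_1+n\alpha\pmod1,\qquad
2N'\le l\le3N',\quad5N'\le n\le6N',
\]
and with all other pairs nonresonant. It satisfies \eqref{sep}, by
\eqref{returns}. Lemma \ref{jump} gives a family $A^\theta$ at scale $N'$,
defined near $\xi$.

At $\theta=\xi$ the critical times of $\xi_1$ are $0,l,n$. Let
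$W=[-KN',n+KN')$, where $K$ is large in terms of $C_0$ and
$\gamma=\gamma_k$. Near $(z,\theta)=(\xi_1,\xi)$ the normal form is
\[
A_W=U_3\,D_3g_3D_2g_2D_1g_1D_0\,V_0 .
\]
Put $w=z-\xi_1$ and $v_i=\theta_i-\xi_i$. Since the $\theta_i$ are critical
of multiplicity one, the minors $\Delta_k(g_1)$, $\Delta_{k'}(g_2)$,
$\Delta_k(g_3)$ are respectively $w-v_1$, $w-v_2$, $w-v_3$ times a unit, up
to negligible errors. All other leading minors of the $g_i$ are units.

Let $G_i=\Lambda^kg_i$, with entries $G_i^{IJ}$ indexed by $k$-element
subsets. Denote $\{1,\dots,k\}$ by $0$ and $\{1,\dots,k-1,k+1\}$ by $1$.
The Desnanot--Jacobi identity reads
\begin{equation}\label{dj}
G_i^{00}G_i^{11}-G_i^{10}G_i^{01}=\Delta_{k-1}(g_i)\Delta_{k+1}(g_i).
\end{equation}
For $i=1,3$ it shows that $G_1^{10}$ and $G_3^{01}$ are units. Let $d_i$ be
the diagonal matrix $\Lambda^kD_i$ divided by its entry of index $0$. Then
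$d_2^1d_1^1=e^{-\gamma n}\cdot(\text{unit})$. Since the spectrum is simple,
$d_i^I/d_i^1$ is negligible for $I\ne0,1$. Consider
\[
f=(G_3d_2G_2d_1G_1)^{00}.
\]
The outer pieces of $W$ have length $KN'$, so
\begin{equation}\label{small}
f=0\quad\Longrightarrow\quad\|F_W\|\le e^{-\gamma KN'+o(N')}.
\end{equation}
Expanding the product gives the identity
\begin{align*}
G_2^{00}f={}&(G_3d_2G_2)^{00}\,(G_2d_1G_1)^{00}\\
&+\sum_{I,J\ne0}G_3^{0I}d_2^I
\bigl(G_2^{00}G_2^{IJ}-G_2^{I0}G_2^{0J}\bigr)d_1^JG_1^{J0}.
\end{align*}
The two factors in the first line are $G_2^{00}\Delta_k(g_3)$ and
$G_2^{00}\Delta_k(g_1)$, up to negligible errors. In the sum the term
$I=J=1$ is computed by \eqref{dj}, and all other terms are negligible
relative to $e^{-\gamma n}$. So $f$ is a unit times
\begin{equation}\label{quad}
(w-a_1(\theta))(w-a_3(\theta))
+e^{-\gamma n}\bigl(\kappa\cdot(w-v_2)+\text{negligible}\bigr),
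\end{equation}
where $a_i-v_i$ is negligible and the function $\kappa$ is a unit. All
these functions are holomorphic, and real on real points. We may assume
that $\kappa$ is constant up to relative error $o(1)$.

Take $v_2=\pm\delta$, where $\delta$ is a small unit and the sign makes
$-\kappa v_2$ positive. Take $v_i=0$ for $i\ne2,3$. By the intermediate
value theorem there is a real negligible $v_3$ with $a_1=a_3$. By
Rouch\'e's theorem \eqref{quad} then has a zero
\[
w=a_1+i\,e^{-\gamma n/2}|\kappa\delta|^{1/2}(1+o(1)).
\]
At this point $\im z\ge e^{-3\gamma N'-o(N')}$, and the cocycle is real.
Lemma \ref{real} gives $\|F_W\|\ge e^{-3C_0\gamma N'-o(N')}$. This
contradicts \eqref{small} when $K$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{plane}]
By Theorem \ref{adjacent}, $A^\circ$ has a dominated splitting
$E^+\oplus E\oplus E^-$ with $\dim E^+=k-1$ and $\dim E=2$. It persists for
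admissible cocycles on the whole strip. Choose a frame $e_1,e_2$ of $E$
over the universal cover, holomorphic in the phase and the cocycle and real
for real data, with
\[
e_1(z+1)=e_1(z),\qquad e_2(z+1)=\varepsilon_2e_2(z),\qquad\varepsilon_2=\pm1.
\]
Let $B(z)$ be the matrix of $A|E$, and let $\varepsilon_1$ be the sign of
$\det B$ on $\R$. We have to show that $\varepsilon_1=\varepsilon_2=1$ and
compute the degree of $B$.

In a frame adapted to the splitting, $F_W$ is the direct sum of
$e^{-|W|L_k}B_W$, multiplied by a scalar unit, and a matrix of size
$O(e^{-c|W|})$, with $c=c(A^\circ)>0$. So the $k$-critical points can be
read from $B$. We use \eqref{nf} for $B$, normalized so that
$\det U_i=\det V_i=1$.

\emph{Signs of critical points.} Let $\Xi_{\rho'}$ be realized at scale
$N'$, let $\theta$ be real, and let $j$ have type $k$. Let $v,v'$ be the
vectors most expanded by $B_{[-N',0)}(\theta_j)$ and by
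$B_{[0,N')}(\theta_j)^{-1}$. Let $\vartheta(x)$ be the angle from the line
of $B_{[0,N')}(x)^{-1}v'$ to the line of $B_{[-N',0)}(x)v$. Since
$\theta_j$ has multiplicity one, $\vartheta(\theta_j)$ is negligible and
$\vartheta'(\theta_j)$ is a unit. Let $\tau_j$ be the sign of
$\vartheta'(\theta_j)$. By continuity it does not depend on $\theta$. The
same construction at $\theta_j+1$ gives $\varepsilon_2\tau_j$.

Let $g$ be the matrix of the normal form at this critical time. Up to
negligible errors and an orientation preserving change of frame, the two
lines are spanned by $(0,1)$ and by the first column of $g$. As
$g_{12}g_{21}=-1+\text{negligible}$ at the critical point,
\begin{equation}\label{tau}
\tau_j=-\operatorname{sign}(g_{11}'g_{21})=\operatorname{sign}(g_{11}'g_{12}).
\end{equation}

\emph{The sign rule.} Put
$\varepsilon(n,n')=\varepsilon_1^n\varepsilon_2^{n'}$. Suppose that $i,j$
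have type $k$, that some $\xi\in\Xi$ satisfies $\xi_j-\xi_i=n\alpha-n'$
with $n=O(N')$, and that $\xi_i$ is nonresonant with the other coordinates
of type $k$. We claim that
\begin{equation}\label{rule}
\tau_i\tau_j=\varepsilon(n,n').
\end{equation}
By symmetry we may take $n>0$, and then $n>N'$. Let $g,\tilde g$ be the
matrices at the critical times $0,n$ of $\xi_i$, and let $D$ be the
diagonal factor between them. The function $f$ of the previous proof is now
\[
f=\tilde g_{11}g_{11}+(D_{22}/D_{11})\,\tilde g_{12}g_{21},
\qquad\operatorname{sign}(D_{22}/D_{11})=\varepsilon_1^n .
\]
After a negligible real change of $\theta_j$, the zeros of $g_{11}$ and
$\tilde g_{11}$ coincide at a point $a$. So $f$ is a unit times
$(z-a)^2+e^{-\gamma n}\kappa$, where $\kappa$ is a unit. By \eqref{tau} the
sign of $\kappa$ is $-\varepsilon(n,n')\tau_i\tau_j$. If it were positive,
$f$ would have a zero at height $e^{-\gamma n/2+o(N')}$. As before, this
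contradicts Lemma \ref{real} on a long window. This proves \eqref{rule}.

We now show that $\varepsilon\equiv1$ and that all the $\tau_j$ are equal,
for a suitable $\Xi$.

\emph{Case (A).} The points $l\alpha$, $|l|\le N'$, are separated by a
constant times $1/N'$, and $\rho N'\to\infty$. So for small $c>0$ there is
a cube $\Xi\subset\Xi^0$ of side $c/N'$ on which the distances in
\eqref{sep} are at least $c/N'$. Apply Lemma \ref{jump} to it. If $K$ is
large, the numbers $n\alpha-n'$ with $0<n\le KN'$ and with prescribed
parities of $n,n'$ are $c/(10N')$-dense in $\R$. Hence \eqref{rule} holds
for every pair $i\ne j$ of type $k$ and for all four parities. This gives
the assertion.

\emph{Case (B).} Let $p/q$ be the approximant, $\beta=q\alpha-p$ and
$\lambda=N'|\beta|$. Then $\lambda\to0$ and $\lambda$ is an $N$-unit.
Moreover
\[
q(n\alpha-n')=(np-n'q)+n\beta.
\]
Let $1,\dots,m$ be the indices of type $k$. Choose integers $r_j$ with
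$r_j/q$ within $1/q$ of the $j$-th coordinate of the center of $\Xi^0$. Put
$r_{m+1}=r_1-1$, $\xi_{m+1}=\xi_1$ and $\tau_{m+1}=\tau_1$. Define
$\Xi\subset\Xi^0$ by
\[
q\xi_j=r_j+y_j,\qquad y_1=0,\quad y_{m+1}=1,\qquad
y_{j+1}-y_j\ge2\lambda\quad(1\le j\le m),
\]
with the coordinates of other types fixed and mutually nonresonant. It
satisfies \eqref{sep} by \eqref{arith}, so Lemma \ref{jump} applies.

Fix $j$, and let $np-n'q=r_{j+1}-r_j$ with $2\lambda\le n\beta\le3\lambda$.
Take $y_{j+1}-y_j=n\beta$ and make the other differences equal to each
other. Then $\xi_{j+1}-\xi_j=n\alpha-n'$ and \eqref{rule} applies. The
solutions $(n,n')$ form a progression with step $(q,p)$, and there are at
least two of them since $q=o(N')$. So $\varepsilon(q,p)=1$. This means that
$\varepsilon(n,n')=\varepsilon_0^{\,np-n'q}$ for some sign $\varepsilon_0$,
and therefore $\tau_j\tau_{j+1}=\varepsilon_0^{\,r_{j+1}-r_j}$. Multiplying
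over $j=1,\dots,m$ gives $\varepsilon_0=1$, and again the assertion
follows.

\emph{The degree.} Now $B$ is periodic, $\det B>0$, and $\tau_j=\tau$ for
all $j$ of type $k$. Fix $\theta\in\Xi$, and modify $A^\theta$ on $E$ by
replacing $B$ with $R_\varphi B$, where $R_\varphi$ is the rotation by
$\varphi$. This is admissible for complex $\varphi$ near $0$. As a real
$\varphi$ increases, forward images of lines turn positively and backward
images turn negatively. So $\partial_\varphi\vartheta\ge1$, and each
$k$-critical point moves with velocity $-\tau\cdot(\text{positive unit})$.

Take $\varphi=-i\tau\delta$ with $\delta$ a small unit. The imaginary parts
of these $m$ critical points are then positive units, and by Lemma
\ref{count} there are no other $k$-critical points. By Lemma \ref{times}
and (C), the cocycle is $k$-dominated on every circle of height in
$[-t,0]$. So the winding number of its multiplier on the real circle is the
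same as at height $-t$, namely $\omega^k$.

On the other hand, for real $x$ the matrix $R_\varphi B(x)$ maps the
closure of one component of $\mathbb{CP}^1\setminus\mathbb{RP}^1$ into that
component. The dominating line in $E$ takes its values in this disc. Deform
it to the constant $\pm i$, and deform $R_\varphi B$ to a loop of
rotations. We see that its multiplier has winding number $\pm\deg B$. The
determinant on $E^+$ is real and contributes nothing. Hence
$|\deg B|=\omega^k$.
\end{proof}

\section{Simplicity and approximation through rationals}\label{rat}

In this section we prove Theorem \ref{simple} and then the main theorem. Of
the earlier notation we keep only the conventions on sequences. The role of
$N$ is played by a prime $q\to\infty$, where $p/q\to\alpha$ and $p$ is
prime to $q$.

We may assume that $d$ is odd. Indeed, if $d$ is even, consider $A\oplus c$
with a small constant $c>0$. Every nearby cocycle in dimension $d+1$ has a
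dominating subbundle which is an analytic graph over $\R^d$, and the
cocycle induced on it is close to $A$.

\subsection{A volume estimate}

Write $w=e^{2\pi ix}$. Let $\mathcal A$ be the real vector space of Laurent
polynomials $A(w)=\sum_{|j|\le D}\hat A_jw^j$ with
$\hat A_{-j}=\overline{\hat A_j}$, where $D\ge1$. Let
$\mathcal O\subset\mathcal A$ be a nonempty open set of cocycles which are
invertible on $|w|=1$. Put $\xi=e^{2\pi ip/q}$ and
$A_q(w)=A(\xi^{q-1}w)\cdots A(w)$. Since $A(w)$ conjugates $A_q(w)$ to
$A_q(\xi w)$,
\[
\det(Y-A_q(w))=P(X,Y)=\sum_{k=0}^d\sum_{|j|\le kD}c_{jk}X^jY^{d-k},
\qquad X=w^q,
\]
with $c_{-j,k}=\overline{c_{jk}}$. The indices $e=(j,k)$ fill a triangle
with $g=(d-1)(Dd-1)$ interior lattice points, and $g$ is even. The interior
coefficients form a point $\mathbf c$ of a real $g$-dimensional space. The
boundary coefficients are determined by
\[
I(A)=\bigl(\det A(w),\ \text{the characteristic polynomials of }
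\hat A_{\pm D}\bigr).
\]

Call $A$ \emph{$q$-generic} if the eigenvalues of $\hat A_D$ are nonzero
with distinct $q$-th powers, the $2dD$ zeros of $\det A$ have distinct
$q$-th powers, and the curve $P=0$ is smooth in $\C^*\times\C$. For $q>d$
this holds outside a proper algebraic subset, since a generic weighted
cyclic permutation matrix has $P=Y^d\pm\det A_q$. The curve then
compactifies to a connected Riemann surface $\Sigma$ of genus $g$,
unramified over $X=0,\infty$. It has the real structure
$\iota(X,Y)=(1/\bar X,\bar Y)$ and the basis of holomorphic differentials
\[
\varpi_e=\frac{X^jY^{d-k}}{Y\,\partial_YP}\,\frac{dX}X,\qquad
e=(j,k)\text{ interior}.
\]
Let $\Jac_{\mathbf c}(\R)$ be the fixed set of $\iota$ in the Jacobian,
with the volume $|\bigwedge_e\varpi_e|$.

Take a point of $\mathcal O$ around which $I$ has constant rank and whose
coefficients generate the full matrix algebra. Let $\mathcal S\subset
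\mathcal O$ be a small compact ball in a nearby level set of $I$, which is
a slice for conjugation by constant matrices. Its points are pairwise
non-conjugate. By Fubini's theorem we can arrange that almost every point
of $\mathcal S$ is $q$-generic for all primes $q>d$. Note that
\[
\dim\mathcal S\ge d^2(2D+1)-(2dD+2d-1)-(d^2-1)=2g .
\]
Let $\mathcal C$ be the set of values of $\mathbf c$ at the $q$-generic
points of $\mathcal S$.

\begin{lemma}\label{volume}
There is $c>0$, independent of $p/q$, such that
$\int_{\mathcal C}\vol\Jac_{\mathbf c}(\R)\,d\mathbf c\ge cq^g$.
\end{lemma}

\begin{proof}
We first embed each fiber of $\mathbf c$ into $\Jac_{\mathbf c}(\R)$. Let
$\pi:\Sigma'\to\Sigma$ be the cyclic cover $X=w^q$. It is the smooth
spectral curve of $A_q(w)$, and the bundle $\mathcal L_A$ of eigenlines on
$\Sigma'$ determines $A_q$ up to constant conjugation \cite{Be}.

The matrix $A(w)$ maps the eigenline at $(w,Y)$ to the eigenline at
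$(\xi w,Y)$. The composition of $q$ such maps is $Y$, and each orbit of
$\xi$ contains at most one zero of $\det A$. So the divisor of this map
depends only on $\Sigma$ and $I(A)$. The same is true of its leading
coefficients at the points over $w=0,\infty$, which are eigenvalues of
$\hat A_{\mp D}$. Hence, for $A,A'$ in one fiber, the quotient of the two
maps is an action of $\Z/q$ on
$\mathcal L_{A'}\otimes\mathcal L_A^{-1}$ which is trivial over the fixed
points. This bundle therefore descends to a class
$\Phi(A')\in\Jac_{\mathbf c}(\R)$.

The map $\Phi$ is injective. Indeed, if two cocycles have the same image,
then after a constant conjugation they have the same $q$-th iterate. Their
quotient is then a function on $\Sigma'$ without zeros or poles, equal to
$1$ over $w=\infty$. So they coincide. In particular $\dim\mathcal S=2g$.

Next we bound the derivative of $\Phi$ from below. We complexify all
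tangent spaces. A matrix Laurent polynomial $G$ defines the covector
$\dot A\mapsto$ (constant term of $\tr G\dot A$). Let $(\cdot)_+$ denote
the part of degree $\ge0$, and put
\[
\mathcal J(G)=(AG)_+A-A(GA)_+ .
\]
This has degrees in $[-D,D]$, and it vanishes on $Hw^j$ for $|j|>D$. So it
is a tangent vector which depends only on the covector. The differentials
of $I$ are spanned by $G=w^j\operatorname{adj}A$ and
$G=w^{\mp D}\hat A_{\pm D}^{\,r}$. For these, $\mathcal J(G)$ is a
commutator of $A$ with a constant matrix. Thus $\mathcal J$ induces a
linear map from the cotangent space of $\mathcal S$ to tangent vectors
modulo conjugation. It is bounded, and \emph{it does not depend on $q$}.

Define $b_k$ by $(P(X,T)-P(X,Y))/(T-Y)=\sum_kb_k(X,Y)T^{d-k}$, so that
$\operatorname{adj}(T-A_q)=\sum_kb_k(X,A_q)T^{d-k}$. When we differentiate
the determinant, the $q$ factors of $A_q$ contribute equally to each
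coefficient. So $dc_e$ is represented by $-qG_e$, where
\[
G_e=M_eA^{-1},\qquad M_e=X^{-j}A_q\,b_k(X,A_q).
\]
Since $AG_e=M_e(\xi w)$, the equation $\dot A=\mathcal J(G_e)$ reads
\[
\dot A(w)=(M_e)_+(\xi w)A(w)-A(w)(M_e)_+(w).
\]
It implies the Lax equation $\dot A_q=[(M_e)_+,A_q]$, and it preserves $P$
and $I$. Under this equation $\mathcal L_A$ moves with velocity equal, up
to sign, to the class in $H^1(\Sigma',\mathcal O_{\Sigma'})$ of the
eigenvalue $X^{-j}Yb_k(X,Y)$ of $M_e$, for the covering by $\{w\ne\infty\}$
and $\{w\ne0\}$ \cite{Gr,Be}. This function comes from $\Sigma$, so it also
represents the velocity of $\Phi$. Its pairing with $\varpi_{e'}$ is the
sum of the residues over $X=0$. Lagrange's formula gives
$\sum_{Y:P=0}Y^{d-k'}b_k/\partial_YP=\delta_{kk'}$. Hence
\[
\varpi_{e'}\bigl(d\Phi(\mathcal J\,dc_e)\bigr)=\pm q\,\delta_{ee'}.
\]
So the $dc_e$ are independent, and for a fixed metric on $\mathcal S$
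\[
q^g\le C\,|\det d\Phi|\,\Bigl\|\bigwedge_e\mathcal J\,dc_e\Bigr\|
\le C'\,|\det d\Phi|\,\Bigl\|\bigwedge_edc_e\Bigr\|.
\]
Integrate over $\mathcal S$, using the coarea formula and the injectivity
of $\Phi$.
\end{proof}

\subsection{Curves through generic points}

The sum $P_\partial$ of the boundary terms of $P$ is the same at all points
of $\mathcal S$. For boundary indices let $h_e=\lim\frac1q\ln|c_e|$, and
let $H$ be the $\Q$-span of those $h_e$ which are finite.

A \emph{configuration} is a set of $g$ points $(X_i,Y_i)\in(\C^*)^2$
invariant under $\iota$. Write $|X_i|=e^{qt_i}$ and $|Y_i|=e^{qs_i}$. A
fixed point of $\iota$ has $t_i=0$ and provides one \emph{coordinate}
$s_i$. A conjugate pair has the form $(\pm t_i,s_i)$ and provides two. So
there are $g$ coordinates. Let $\mathcal M$ be the $g\times(g+1)$ matrix
whose $i$-th row consists of the interior monomials $X_i^jY_i^{d-k}$ and of
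$P_\partial(X_i,Y_i)$. The configuration lies on the curve if and only if
$\mathcal M\binom{\mathbf c}1=0$.

\begin{lemma}\label{generic}
There are $A\in\mathcal S$, depending on $q$, and a configuration on its
curve such that:
\begin{itemize}
\item[\rm(i)] the coordinates have finite limits, which are linearly
independent over $\Q$ modulo $H$;
\item[\rm(ii)] each maximal minor of $\mathcal M$, as a polynomial in the
$X_i,Y_i$, is in absolute value at least $1/q$ times its largest term;
\item[\rm(iii)] $|\sin\arg Y_i|\ge1/q$ for the conjugate pairs.
\end{itemize}
\end{lemma}

\begin{proof}
Since $g$ is even, adding $g/2$ conjugate pairs identifies
$\Jac_{\mathbf c}(\R)$ with the $\iota$-invariant classes of degree $g$.
Almost every such class contains a unique effective divisor, which is a
configuration and determines $\mathbf c$. Differentiating $P(X_i,Y_i)=0$
gives
\[
\bigwedge_edc_e\wedge\bigwedge_e\sum_i\varpi_e(X_i,Y_i)
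=\pm\bigwedge_i\frac{dX_i}{X_i}\wedge\frac{dY_i}{Y_i},
\]
because the determinant of the monomials and the factors $Y\partial_YP$
cancel. By Lemma \ref{volume}, the configurations lying on curves from
$\mathcal C$ have volume at least $cq^g$ in logarithmic variables.

We use the following consequence of the Remez inequality. For a Laurent
polynomial of bounded degree, the configurations at which it is smaller
than $\epsilon$ times its largest term fill a proportion $O(\epsilon^{c})$
of each cell of size one in the logarithmic variables.

All coefficients of $P$ are at most $e^{Cq}$, and the three vertex
coefficients are at least $e^{-Cq}$. So at a point of any of our curves
with $|t|+|s|\ge C'$, the value of $P_\partial$ is at most
$e^{-cq(|t|+|s|)}$ times its largest term. Such points form a set of volume
$o(1)$. Discarding volume $o(q^g)$, we may thus assume that the coordinates
are bounded by $C'$, and then that (ii) and (iii) hold. Finally, the
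vectors in $\R^g$ which are dependent modulo $H$ lie in an open set of
arbitrarily small measure $\epsilon$. Excluding it costs volume
$O(\epsilon q^g)$ and ensures (i).
\end{proof}

\begin{proof}[Proof of Theorem \ref{simple}]
Let $A^*\in\mathcal S$ be the limit of the cocycles of Lemma
\ref{generic}. We show that each multiple exponent of $(\alpha,A^*)$ is
double, and belongs to a two-dimensional bundle of a dominated splitting
which has an invariant orientation. This is enough. On such a bundle $A^*$
is, in an analytic frame, a positive scalar times an $\SL(2,\R)$ cocycle,
and analytic $\SL(2,\R)$ cocycles with positive exponent are dense
\cite[Theorem 1]{Av2}. So $A^*$ is a limit of cocycles with simple
spectrum, and $D$ and $\mathcal O$ were arbitrary.

From now on $t_i,s_i$ denote the limits. Let
$w_{ie}=jt_i+(d-k)s_i$ for a monomial $e=(j,k)$. For the last column of
$\mathcal M$ let $w_{i\partial}$ be the maximum of $h_e+w_{ie}$ over the
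boundary. Maximize $\sum\pi_{ie}w_{ie}$ over nonnegative $g\times(g+1)$
matrices with row sums $g+1$ and column sums $g$. Linear programming
duality gives numbers $T_i$ for the rows and $h_e$ for the columns, with
$h_\partial=0$, such that $h_e+w_{ie}\le T_i$, with equality on the support
of a maximizer. Join a row to a column when equality holds. By the choice
of the sums, every column has a neighbor and
\begin{equation}\label{hall}
\text{any $r\ge1$ rows have at least $r+1$ neighbors.}
\end{equation}
By Hall's theorem there is a perfect matching after any one column is
deleted. Multiply the entries of $\mathcal M$ by $e^{q(h_e-T_i)}$. By (ii)
all maximal minors of the resulting matrix are units. Cramer's rule now
shows that $\frac1q\ln|c_e|\to h_e$ for the interior indices as well.

Let $L^k(t)$ be the exponents of $(\alpha,A^*)$ on $|w|=e^t$. For small
$t$,
\begin{equation}\label{trop}
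T(t,s):=\max_{e=(j,k)}\bigl(h_e+jt+(d-k)s\bigr)
=\max_k\bigl(L^k(t)+(d-k)s\bigr).
\end{equation}
The inequality $\le$ follows from Cauchy's estimates and the uniform bound
$\|\Lambda^kA_q\|\le e^{q(L^k(t)+o(1))}$, which comes from unique
ergodicity and subadditivity (compare \cite[Lemma 5.1]{AJS}). The
inequality $\ge$ follows from Jensen's formula in $Y$ and (F1). We say that
a monomial is \emph{maximal} at $(t,s)$ if it attains the first maximum in
\eqref{trop}. Note that $T_i=T(t_i,s_i)$.

Let $s_*=L_{a+1}=\dots=L_b$ be an exponent of multiplicity $b-a\ge2$. The
set $\mathcal E$ of monomials maximal at $(0,s_*)$ is symmetric under
$j\mapsto-j$, and the extreme values of $k$ on it are $a$ and $b$. So the
interior indices $(0,k)$, $a<k<b$, lie in the relative interior of its
convex hull. If one of them is joined to the row $i$, then all of
$\mathcal E$ is maximal at $(t_i,s_i)$. This forces $s_i=s_*$, and also
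$t_i=0$ unless $\mathcal E\subset\{j=0\}$. By (i), the rows with $s_i=s_*$
are one fixed point or one conjugate pair. Let $r\in\{1,2\}$ be their
number.

Delete these rows. By \eqref{hall} each component of the remaining graph
has more columns than rows, so there are at most $r+1$ components. Among
them are the $b-a-1$ isolated columns $(0,k)$, $a<k<b$. Assign each
monomial to the component of its column. Within one component, differences
of the $h_e$ lie in the $\Q$-span $H'$ of $H$ and the coordinates of the
remaining rows.

If there were only one other component, comparison of two elements of
$\mathcal E$ with $k=a$ and $k=b$ would give $s_*\in H'$, contrary to (i).
So $r=2$, $b-a=2$, and there are exactly two other components. As
$t_i\ne0$, we have $\mathcal E\subset\{j=0\}$. Moreover, no monomial $e$
with $j\ne0$ is maximal at $(t_i,s_*)$. Otherwise two of $e$, $(0,a)$,
$(0,b)$ would be in the same component, giving a nontrivial rational
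relation between $t_i$ and $s_*$ modulo $H'$.

Since $\mathcal E\subset\{j=0\}$, the function $T$ does not depend on $t$
around $(0,s_*)$. By \eqref{trop}, $L^a(t)$ and $L^b(t)$ are constant for
small $t$. By (F2), $s_*$ is the exponent of a two-dimensional bundle $E$
of a dominated splitting.

At $(X_i,Y_i)$, and also for $|X|=1$ and $|Y|=e^{qs_*+o(q)}$, all terms of
$P$ are negligible compared with each of the three terms of
\[
Y^{d-b}\bigl(c_{0,a}Y^2+c_{0,a+1}Y+c_{0,b}\bigr).
\]
By (iii) the roots of this real quadratic polynomial are $Y_i$ and
$\bar Y_i$, up to a negligible relative error. By Rouch\'e's theorem, for
every $|w|=1$ the eigenvalues of $A_q(w)$ in positions $a+1$ and $a+2$,
ordered by modulus, are not real. They are the eigenvalues on the
continuation of $E$ to the nearby cocycle $(p/q,A)$. A real linear map of a
plane with nonreal eigenvalues defines an orientation, and $A(w)$
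conjugates $A_q(w)$ to $A_q(\xi w)$. So this continuation has an invariant
orientation, and by continuity so does $E$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Stable cocycles form an open set by definition. By Theorem \ref{simple} and
(F1), every nonempty open set contains a nonempty open subset on which the
spectrum is simple. There the $\omega^k$ are nonnegative integers, and they
are upper semicontinuous by convexity and (F1). A cocycle which minimizes
$\sum_k\omega^k$ on this subset is therefore stable. So stable cocycles are
dense. A stable cocycle is $k$-dominated whenever $\omega^k=0$. By Theorem
\ref{adjacent} the bundles of the resulting splitting have dimension at
most two. By Theorem \ref{plane} those of dimension two are Herman planes.
\end{proof}

\appendix

\section{Interpolation along orbits}\label{app}

\begin{proof}[Proof of Lemma \ref{interp}]
Let $\ell(z)=\ln|1-e^{2\pi iz}|$. Let $W$ be a window and $|\im z|\le4t$,
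and let $l_0\in W$ minimize $\ell(z+l\alpha)$. We claim that
\begin{equation}\label{prod}
\sum_{l\in W\setminus\{l_0\}}\ell(z+l\alpha)=o(N).
\end{equation}
Let $q,Q$ be as in \eqref{scale}. On the horizontal circle through $z$, the
function $\max(\ell,-\ln q)$ has mean $o(1)$ and variation $O(\ln q)$. Cut
$W$ into blocks of length $q$ and a remainder. By the Denjoy--Koksma
inequality the sum of this function over the blocks is $o(N)$. The points
of the remainder are $1/(2q)$-separated, so they contribute $O(q)$. The
truncation affects $J=O(N/q)$ terms, and the corresponding points are
$1/(2Q)$-separated. Without $l_0$, its total effect is
\[
O\Bigl(\sum_{i\le J}\ln\frac Qi\Bigr)
=O\Bigl(\frac Nq\ln\frac{qQ}N\Bigr)=o(N).
\]
This proves \eqref{prod}.

For one of the given points $x$ put
$p_x(z)=\prod_{x'\ne x}(1-e^{2\pi i(z-x')})$, where $x'$ runs over the
other points. By \eqref{prod} and the separation hypothesis, $p_x$ is
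moderate on $|\im z|\le3t$ and $p_x(x)$ is a unit. So the Taylor
coefficients of $p_x^{-r-1}$ at $x$ are moderate. Multiplying $p_x^{r+1}$
by a polynomial of degree $r$ in $e^{2\pi iz}$ with moderate coefficients,
we obtain any prescribed bounded $r$-jet at $x$ and the zero $r$-jet at all
other points. Now sum over the $O(N)$ points $x$. In the real case replace
the sum $f$ by $(f(z)+\overline{f(\bar z)})/2$.
\end{proof}

\end{document}
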